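# Rigidity and biinterpretability for the truth-table, weak truth-table and arithmetic degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the truth-table degrees, the weak truth-table degrees and the arithmetic degrees are rigid, and that each is biinterpretable without parameters with second-order arithmetic. In particular, Turing reducibility is definable in the truth-table degrees. The proof uses no representation theorem for automorphisms. It also shows that distinct cones are never isomorphic, and that every jump ideal of Turing degrees is rigid and biinterpretable with its ω-model.

## 1. Introduction

Throughout, $r$ is one of the reducibilities tt (truth-table), wtt (weak truth-table), T (Turing) and a (arithmetic). We write $\mathcal D_r$ for the partial order of $r$-degrees and $[X]$ for the $r$-degree of a real $X\in2^\omega$.

### Previous results

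Slaman and Woodin [SW2] proved that every automorphism of $\mathcal D_{\rm T}$ is induced by an arithmetic function. They also proved that rigidity of $\mathcal D_{\rm T}$ is equivalent to its biinterpretability with second-order arithmetic. OpenAI recently announced that $\mathcal D_{\rm T}$ is rigid. Marks's exposition combines the Slaman–Woodin representation with a coding argument in the 2-adic integers. I rely on [KH] for the description of these two works.

For a jump ideal of Turing degrees containing $\mathbf 0^{(\omega)}$, Shore [Sh2] proved that every automorphism fixes the degrees above $\mathbf 0''$. He also characterized the definable relations that are invariant under the double jump.

Anderson [An] proved that every automorphism of $\mathcal D_{\rm tt}$ is the identity on some cone. He asked whether countable antichains can be coded in $\mathcal D_{\rm tt}$ by finitely many parameters, and whether $\le_{\rm T}$ is definable there.

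Kjos-Hanssen [KH] proved that an automorphism of $\mathcal D_{\rm tt}$ or $\mathcal D_{\rm wtt}$ induced by a Baire measurable function is trivial, and that both structures are rigid under ZF + AD. He left rigidity in ZFC open [KH, Question 1.6]. He also explained why the 2-adic argument fails for $\mathcal D_{\rm a}$: it iterates a reduction, and so uses unboundedly many jumps [KH, §6.4]. I know of no earlier proof that $\mathcal D_{\rm a}$ is rigid.

### New results

**Theorem A.** *If $\rho:\mathcal D_r(\ge\mathbf a)\to\mathcal D_r(\ge\mathbf b)$ is an order isomorphism between two cones, then $\mathbf a=\mathbf b$ and $\rho$ is the identity. In particular, $\mathcal D_{\rm tt}$, $\mathcal D_{\rm wtt}$ and $\mathcal D_{\rm a}$ are rigid.*

Call a nonempty set $M\subseteq2^\omega$ a *closed class* if it is closed under join, closed downward under $\le_{\rm T}$, and closed under the jump (the ω-jump when $r={\rm a}$). Put $\mathcal D_r(M)=\{[X]:X\in M\}$. The main case is $M=2^\omega$.

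**Theorem B.** *Let $M$ and $M'$ be closed classes.*

1. *If $\rho:\mathcal D_r(M)\to\mathcal D_r(M')$ is an order isomorphism, then $M=M'$ and $\rho$ is the identity.*
2. *The structure $(\omega,M,+,\times,\in)$ has a parameter-free interpretation in $(\mathcal D_r(M),\le)$ for which the relation "$\bar{\mathbf c}$ codes a real of degree $\mathbf x$" is definable without parameters. The formulas do not depend on $M$.*

By (2), a relation on $\mathcal D_r(M)$ is definable exactly when the corresponding relation on reals is definable in $(\omega,M,+,\times,\in)$. This gives the following.

**Corollary C.** *Turing reducibility, the jump, and the set of degrees of c.e. sets are definable without parameters in $\mathcal D_{\rm tt}$ and in $\mathcal D_{\rm wtt}$. The ω-jump is definable without parameters in $\mathcal D_{\rm a}$. The Turing degrees of the arithmetic sets form a rigid partial order.*

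Theorem 7.2 also answers Anderson's coding question. Rigidity and biinterpretability of the full structure $\mathcal D_{\rm T}$ are the known special case. We reprove them and do not use them.

### The method

The known argument needs a single function that represents $\rho$ at many different reals. We use only that the image of one generic real is computed from that real and a fixed oracle. The functional doing this may have nothing to do with $\rho$ at other reals.

The first new idea is to take a generic $Y$ in the *range* of $\rho$ and pull it back to a real $W$. Finite changes of $Y$ cost nothing in degree, and they perturb $W$. We cannot control these perturbations, so we code information in a way that does not depend on their values.

For $r\ne{\rm a}$ we code a real as the ratio of two perturbations. The halving step and the bounded search that read this ratio come from Marks's argument as adapted in [KH]. For $r={\rm a}$ a second new idea replaces iteration: we code a real into the graph that records which pairs in a family of involutions commute.

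The bound in Section 3 is in the tradition of Nerode and Shore [NS]. Sections 7 and 8 borrow the use of minimal solutions of a meet condition from [SW1], and the generation of sequences by joins and meets from [Sh1].

## 2. Preliminaries

Put
$$X^\sharp=X^{(4)}\quad(r\ne{\rm a}),\qquad X^\sharp=X^{(\omega+4)}\quad(r={\rm a}).$$
If $X\le_{\rm T}S$ or $X\le_rS$, then $X^\sharp\le_{\rm T}S^\sharp$. Closed classes are closed under $\sharp$. We identify tuples and arrays of reals with their joins.

An *$r$-functional* is:

- a Turing functional, if $r={\rm T}$;
- a Turing functional with a computable bound on its use, if $r={\rm wtt}$;
- a Turing functional total on all oracles, if $r={\rm tt}$;
- a map $X\mapsto\Phi(X^{(n)})$ with $\Phi$ a Turing functional, if $r={\rm a}$.

An equation between values of functionals includes the assertion that they are total.

Fix the usual effective list $(\Psi_i)$ of possibly partial $r$-reductions. Call $i$ an *$S$-index* if $\Psi_i(S)$ is total. The relation "$i,j$ are $S$-indices and $\Psi_i(S)\le_r\Psi_j(S)$" is $\Sigma^0_3$ in $S$, or in $S^{(\omega)}$ when $r={\rm a}$. Hence:

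**(I)** $S^\sharp$ decides which numbers are $S$-indices, and decides the order, join and meet relations among the degrees they represent. It computes $\Psi_i(S)$ uniformly in an $S$-index $i$.

Call $G$ *generic over $C$* if it is 1-generic relative to $C^{\sharp\sharp}$. We use four standard facts.

**(G1)** Some $G\le_{\rm T}C^{\sharp\sharp\sharp}$ is generic over $C$, and no $G\le_{\rm T}C^{\sharp\sharp}$ is. Genericity over $C$ is preserved by $C$-computable homeomorphisms, in particular by finite modifications. It implies genericity over every real that is $\le_{\rm T}C$ or $\le_rC$.

**(G2)** Let $\alpha<\omega\cdot3$. If $G$ is 1-generic relative to $C^{(\alpha)}$, then $(G\oplus C)^{(\alpha)}$ is computed from $G\oplus C^{(\alpha)}$ by a functional depending only on $\alpha$.

This follows by effective induction from the uniform reduction $(G\oplus Z)'\le_{\rm T}G\oplus Z'$ for $G$ 1-generic relative to $Z$.

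**(G3)** Suppose that a property of $G$ is $\Pi^0_2$ in $(G\oplus C)^\sharp$ and holds of some $G$ generic over $C$. Then it holds of all generics over $C$ in some neighbourhood of $G$.

Indeed, the property is decided by one bit of $(G\oplus C)^{\sharp\sharp}$. By (G2), that bit is continuous on the generics.

**(G4)** The pair $(G,H)$ is generic over $C$ if and only if $G$ is generic over $C$ and $H$ is generic over $C\oplus G$.

This is the product theorem for relative 1-genericity [Yu], combined with (G2).

**Lemma 2.1.**

(a) *Let $\Phi$ be a Turing functional. Suppose that $\Phi(E,G')=Z$ for every finite modification $G'$ of $G$ that agrees with $G$ on a fixed finite set. Then $Z\le_{\rm T}E$. If $\Phi$ is a tt- or wtt-functional, then $Z\le_{\rm tt}E$ or $Z\le_{\rm wtt}E$ respectively.*

(b) *If $G$ is generic over $E\oplus Z$ and $Z\le_rE\oplus G$, then $Z\le_rE$.*

*Proof.* (a) To compute $Z(n)$, search for a string $\sigma$, consistent with $G$ on the fixed finite set, such that $\Phi(E,\sigma)(n)$ converges. The answer is correct because $\sigma$ extends to an allowed $G'$. The search respects any use bound of $\Phi$. If $\Phi$ is total on all oracles, so is the search.

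(b) For $r\ne{\rm a}$, apply (G3) and (a). For $r={\rm a}$, (G2) gives $Z\le_{\rm T}E^{(n)}\oplus G$ for some $n$. Then (G3) and (a) give $Z\le_{\rm T}E^{(n)}$. ∎

## 3. Bounding an isomorphism

An *ideal* is a nonempty set of degrees closed downward and under joins. A *segment with base $A$* is a set $\{\mathbf x\in I_0:\mathbf x\ge[A]\}$, where $I_0$ is an ideal containing $[A]$. Cones and ideals are segments. An order isomorphism between segments preserves joins and existing meets.

Let $\rho:I\to J$ be an isomorphism between segments with bases $A$ and $B$. Say that a real $S\ge_{\rm T}A\oplus B$ *bounds* $\rho$ if
$$\rho[X]=[Z]\quad\Longrightarrow\quad X\le_{\rm T}(Z\oplus S)^\sharp\ \text{ and }\ Z\le_{\rm T}(X\oplus S)^\sharp .$$

For an array of reals $D=(D_\tau)_{\tau\in2^{<\omega}}$, put $D^X=\bigoplus_nD_{X\upharpoonright n}$. Note that $D^X\le_{\rm tt}D\oplus X$.

**Lemma 3.1.** *Let $D$ be generic over $A$. For every real $X$ and every string $\tau$,*
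$$\tau\subset X\iff D_\tau\le_rD^X\oplus A .$$

*Proof.* The forward implication is trivial. For the converse, fix $\tau$. We first show that for every $X\not\supset\tau$, the pair $(D_\tau,D^X)$ meets every dense set $\mathcal E\le_{\rm T}A^{\sharp\sharp}$ of finite conditions.

Take a finite condition on $D$. Choose $N>|\tau|$ greater than the length of every string whose column the condition mentions. Treat in turn each $\sigma\in2^N$ that does not extend $\tau$.

At the turn of $\sigma$, the columns indexed by proper extensions of $\sigma$ are untouched. The current values of $D_\tau,D_{\sigma\upharpoonright0},\dots,D_{\sigma\upharpoonright N}$ form a finite condition on the pair, and these columns are distinct. Extend this condition to a member of $\mathcal E$, and copy the new values into these columns. For $n>N$, copy column $n$ of the second component into $D_\nu$ for every $\nu\supset\sigma$ of length $n$.

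The final condition ensures that $(D_\tau,D^X)$ meets $\mathcal E$ for all $X\not\supset\tau$. The conditions obtained in this way form a dense set that is c.e. in $\mathcal E$, so $D$ meets it. This proves the assertion.

It follows that $(D_\tau,D^X)$ is 1-generic relative to $A^\sharp$ whenever $\tau\not\subset X$. Hence $D_\tau\not\le_{\rm T}D^X\oplus A^\sharp$. But $D^X\oplus A^\sharp$ computes every real that is $\le_rD^X\oplus A$, using (G2) when $r={\rm a}$. ∎

**Lemma 3.2.** *Let $D$ be generic over $A\oplus B$, with $[D\oplus A]\in I$ and $[D\oplus B]\in J$. Suppose that $S$ computes:*

- *$A$, $B$, and representatives of $\rho[D\oplus A]$ and $\rho^{-1}[D\oplus B]$;*
- *uniformly in $\tau$, representatives of $\rho[D_\tau\oplus A]$ and $\rho^{-1}[D_\tau\oplus B]$.*

*Then $S$ bounds $\rho$.*

*Proof.* Let $D^*\in\rho[D\oplus A]$ and $D^*_\tau\in\rho[D_\tau\oplus A]$ be the given representatives. Suppose $\rho[X]=[Z]$, and take $Z_1\in\rho[D^X\oplus A]$. Then $Z_1\le_rZ\oplus D^*$. By Lemma 3.1,
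$$\tau\subset X\iff D^*_\tau\le_rZ_1 .$$
By (I), applied to $Z\oplus D^*\oplus\bigoplus_\tau D^*_\tau$, the right side is decidable in $(Z\oplus S)^\sharp$. The other inequality is symmetric. ∎

## 4. The local theorem

**Theorem 4.1.** *Let $\rho:I\to J$ be an isomorphism between segments with bases $A$ and $B$, bounded by $S$. Put $C=S^\sharp$. Suppose that some triple $(G,H,Y)$ generic over $C$ satisfies $[G\oplus H\oplus A]\in I$ and $[Y\oplus B]\in J$. Then $[X]\le\rho[X]$ for every $X\le_{\rm T}S$ with $[X]\in I$.*

*Proof of Theorem A from Theorem 4.1.* Let $\rho[X]=[Z]$. Lemma 3.2 involves only countably many reals, so some $S\ge_{\rm T}X\oplus Z$ bounds $\rho$. The hypothesis about generics is automatic for cones. Applying Theorem 4.1 to $\rho$ and to $\rho^{-1}$ gives $[X]=[Z]$. ∎

We begin the proof of Theorem 4.1. Fix $X$ and a real $X^*\in\rho[X]$. Then $B\le_rX^*\le_{\rm T}C$.

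A *$C$-functional* is a Turing functional with the additional oracle $C$. Suppose that $V$ is generic over $S$ and $[V\oplus A]\in I$. Since $S$ bounds $\rho$, every member of $\rho[V\oplus A]$ is computable from $(V\oplus S)^\sharp\equiv_{\rm T}V\oplus C$. So it is the value at $V$ of a $C$-functional. The same holds for $\rho^{-1}$.

We may therefore fix $C$-functionals $f,h,g$ with
$$f(G)\in\rho[G\oplus A],\qquad h(H)\in\rho[H\oplus A],\qquad W:=g(Y)\in\rho^{-1}[Y\oplus B].$$
Note that $\rho[W]\le[Y\oplus X^*]$. We never assume that these functionals represent $\rho$ or $\rho^{-1}$ at any other argument.

They have the following property.

**(N)** For every sufficiently large $k$, $f$ is defined and takes infinitely many values on the finite modifications of $G$ that extend $G\upharpoonright k$. The same holds for $g$ and $Y$.

To see this, note that $f$ is defined there by (G3). If it were constant there, Lemma 2.1(a) would give $f(G)\le_{\rm T}C$. Then $G\le_{\rm T}(f(G)\oplus S)^\sharp\le_{\rm T}C^\sharp$, contrary to (G1). So $f$ takes values different from $f(G)$ at modifications arbitrarily near $G$. By continuity there are infinitely many such values. The argument for $g$ is the same.

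Sections 5 and 6 prove the decoding inequality
$$X\le_r X^*\oplus f(G)\oplus h(H)\oplus Y.\tag{$*$}$$

Theorem 4.1 follows from it. Put $Q=X^*\oplus f(G)\oplus h(H)$, so that $[Q]=\rho[X\oplus G\oplus H]$. The real $Y$ is generic over $C\oplus G\oplus H$, which computes $X\oplus Q$. By $(*)$ and Lemma 2.1(b), $X\le_rQ$.

Thus $[X\oplus B]\le[Q]$, and in particular $[X\oplus B]\in J$. Take $X_0\in\rho^{-1}[X\oplus B]$. Then $X_0\le_rX\oplus G\oplus H$. Also $X_0\le_{\rm T}C$, because $S$ bounds $\rho$. Lemma 2.1(b) gives $X_0\le_rX$. Hence $[X\oplus B]\le\rho[X]$, as required.

## 5. Proof of $(*)$ for tt, wtt and T

Identify a real $V$ with the 2-adic integer $\sum_nV(n)2^n\in\mathbb Z_2$. Addition, subtraction, multiplication, and halving of even elements are given by tt-functionals.

### Step 1. Identities on a neighbourhood

Let $\xi$ range over $\{1,X\}$. The reals $G+H$, $G+2H$ and $G+\xi W$ are generic over $C$. For the last of these, use that $G$ is generic over $C\oplus Y$, which computes $\xi W$. Choose $C$-functionals $f_1,f_2,u_\xi$ with
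$$f_1(G+H)\in\rho[(G+H)\oplus A],\qquad f_2(G+2H)\in\rho[(G+2H)\oplus A],$$
$$u_\xi(G+\xi W)\in\rho[(G+\xi W)\oplus A].$$

Each of $G$ and $G+\xi W$ is tt-reducible to the join of the other with $W\oplus X$. Also $G+H\le_{\rm tt}G\oplus(G+2H)$ and $G\le_{\rm tt}(G+H)\oplus H$. Applying $\rho$, we obtain $r$-functionals $\Phi_\xi,\Phi'_\xi,\Gamma,\Gamma'$ with
$$u_\xi(G+\xi g(Y))=\Phi_\xi\big(f(G),Y,X^*\big),\tag{1}$$
$$f(G)=\Phi'_\xi\big(u_\xi(G+\xi g(Y)),Y,X^*\big),\tag{2}$$
$$f_1(G+H)=\Gamma\big(f(G),f_2(G+2H)\big),\tag{3}$$
$$f(G)=\Gamma'\big(f_1(G+H),h(H)\big).\tag{4}$$
These identities are $\Pi^0_2$ in $G\oplus H\oplus Y\oplus C$. By (G3), there is $k$ such that they hold at every triple generic over $C$ that agrees with $(G,H,Y)$ on the first $k$ bits of each component.

Let
$$\mathcal T=\{T\in2^k\mathbb Z_2:T\le_{\rm T}C\oplus Y\}.$$
This is an additive group. By (N) and continuity of $g$, there is a finite modification $Y_1\supset Y\upharpoonright k$ of $Y$ such that
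$$\alpha:=g(Y)-g(Y_1)$$
is a nonzero element of $\mathcal T$. By (G1) and (G4), the identities hold at $(G+T,H+T',Y)$ and at $(G+T,H+T',Y_1)$ for all $T,T'\in\mathcal T$.

### Step 2. Translation and halving

For $T\in\mathcal T$ write $\langle T\rangle=f(G+T)$. This is a continuous function of $T\in\mathcal T$. Let $P$ be the right side of $(*)$. Both $Y_1$ and $f_2(G+2H)$ are $\le_rP$.

Call a partial map $t:\mathcal T\to\mathcal T$ *realized* if a single $r$-functional sends $(\langle T\rangle,P)$ to $\langle t(T)\rangle$ for every $T$ in the domain of $t$. Compositions of realized maps are realized.

Apply (1) at $(G+T,H,Y)$ and (2) at $(G+T+\xi\alpha,H,Y_1)$. The argument of $u_\xi$ is the same in both, so
$$\langle T+\xi\alpha\rangle=\Phi'_\xi\big(\Phi_\xi(\langle T\rangle,Y,X^*),Y_1,X^*\big).$$
We may also interchange $Y$ and $Y_1$. Hence the translations by $\pm\alpha$ and by $\pm X\alpha$ are realized.

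For $T\in2\mathcal T$, apply (3) at $(G+T,H-T/2,Y)$ and (4) at $(G+T/2,H,Y)$. This gives
$$\langle T/2\rangle=\Gamma'\big(\Gamma(\langle T\rangle,f_2(G+2H)),h(H)\big).$$
So halving is realized.

### Step 3. A parity test

A finite modification of $G$ differs from $G$ by an integer. So by (N) there is $j$ such that $\chi(T)=\langle T\rangle(j)$ is not constant on $\mathcal T\cap\alpha\mathbb Z_2$.

Since $\chi$ is continuous at $0$, there is a largest $s\ge0$ such that $\chi$ is not constant on $\mathcal T\cap2^s\alpha\mathbb Z_2$. Put $\beta=2^s\alpha$ and $b=\chi(0)$. Then $\chi=b$ on $\mathcal T\cap2\beta\mathbb Z_2$. By Step 2, the translations by $\pm\beta$ and by $X\beta$ are realized.

Choose $T_1\in\mathcal T\cap\beta\mathbb Z_2$ with $\chi(T_1)\ne b$. Then $T_1/\beta$ is odd. By continuity, choose $d\ge1$ such that $\chi\ne b$ on $\mathcal T\cap(T_1+2^d\beta\mathbb Z_2)$. For every $\eta\in\mathbb Z_2$ with $\eta\le_{\rm T}C$,
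$$\eta\text{ is odd}\iff\chi\big((\eta+2c)\beta\big)\ne b\ \text{ for some integer }c\text{ with }0\le c<2^d.\tag{5}$$
Indeed, if $\eta$ is even, all these arguments lie in $2\beta\mathbb Z_2$. If $\eta$ is odd, some such $c$ satisfies $\eta+2c\equiv T_1/\beta\pmod{2^d}$.

The test (5) uses a fixed finite list of realized translations. So a single $r$-functional finds the parity of $\eta$ from $(\langle\eta\beta\rangle,P)$.

### Step 4. Reading $X$

Let $\eta_0=X$ and $\eta_{n+1}=(\eta_n-X(n))/2$. Then $X(n)$ is the parity of $\eta_n$. Translating $\langle0\rangle=f(G)$ by $X\beta$ shows that $\langle\eta_0\beta\rangle\le_rP$.

Given $(\langle\eta_n\beta\rangle,P)$, find $X(n)$ by (5), translate by $-\beta$ if $X(n)=1$, and halve. This is one $r$-functional, independent of $n$. It produces $X(n)$ and $\langle\eta_{n+1}\beta\rangle$.

To compute $X(n)$ from $P$, run this functional $n+1$ times in composition. This is a Turing reduction. For $r={\rm tt}$ it halts on every oracle, because each stage does. For $r={\rm wtt}$, composing the use bounds gives a bound computable in $n$. So $X\le_rP$. ∎

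## 6. Proof of $(*)$ for arithmetic reducibility

We may now compose only boundedly many functionals, but we may test reals for equality.

### Step 1. A graph that codes $X$

Fix a computable bijection $\operatorname{code}:2^{<\omega}\to\omega$ and let $n_i=5+\operatorname{code}(X\upharpoonright i)$. Every infinite subset of $\{n_i:i\in\omega\}$ computes $X$.

Let $(\gamma_j)$ be an effective list of the locally constant functions $2^\omega\to\omega$. Write $H=0^{j_0}10^{j_1}1\cdots$, and put $c_i(V)=\gamma_{j_i}(V)\bmod n_i$. Define $V\sim V'$ to mean that, for some $i$,
$$c_l(V)=c_l(V')\text{ for all }l<i,\qquad c_i(V)-c_i(V')\equiv\pm1\pmod{n_i}.$$
This relation is symmetric, irreflexive, and effectively open in $X\oplus H$.

**Lemma 6.1.** *Let $(W_p)_{p\in\omega}$ be a sequence of reals, uniformly computable in $C\oplus Y$, with infinitely many distinct terms. Consider the graph $\{(p,q):W_p\sim W_q\}$. The lengths $n\ge5$ of its induced cycles form an infinite subset of $\{n_i:i\in\omega\}$.*

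*Proof.* Take an induced cycle of length $n\ge5$. Let $i$ be least such that $p\mapsto c_i(W_p)$ is not constant on the cycle, and let $F$ be a fibre of this map on the cycle. Every vertex of the cycle outside $F$ is adjacent to all of $F$ or to none of it.

Suppose $|F|\ge2$. Some vertex $v\notin F$ of the cycle has a neighbour in $F$, so $F$ consists exactly of the two neighbours of $v$. Take one of these and consider its other neighbour. Since $n\ge5$, that vertex is outside $F$ and is adjacent to only one member of $F$. This is a contradiction.

So the fibres are singletons, and $c_i$ embeds the cycle into the cycle of length $n_i$. Hence $n=n_i$.

For infinitude, suppose that any values $j_0,\dots,j_{i-1}$ have been specified. Infinitely many distinct $W_p$ share the same values of $c_0,\dots,c_{i-1}$. Choose $n_i$ of them, and choose $j_i$ so that $c_i$ takes distinct values on them. They then form an induced cycle of length $n_i$.

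Thus, for each $N$, the strings that secure such a cycle in this way for some $i\ge N$ form a dense set that is c.e. in $C\oplus Y$. Since $H$ is generic over $C\oplus Y$, it meets each of these sets. ∎

### Step 2. Involutions

Choose a sequence of pairs of strings $(\sigma_e,\tau_e)$, computable in $X\oplus H$, such that
$$V\sim V'\iff\exists e\ (\sigma_e\subset V\text{ and }\tau_e\subset V').$$
Let $a_V$ and $b_V$ be the characteristic functions of $\{e:\sigma_e\subset V\}$ and $\{e:\tau_e\subset V\}$. In this section, sums and products of reals are taken bitwise modulo 2.

Irreflexivity gives $a_Vb_V=0$. Hence
$$\theta_V(x,y)=(x+a_V,\ y+b_Vx)$$
is an involution of $2^\omega\times2^\omega$, computable from $V\oplus X\oplus H$. Direct calculation gives
$$\theta_{V'}\theta_V(x,y)=\big(x+a_V+a_{V'},\ \ y+(b_V+b_{V'})x+a_Vb_{V'}\big),$$
$$(\theta_{V'}\theta_V)^2(x,y)=\big(x,\ \ y+a_Vb_{V'}+a_{V'}b_V\big).$$
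The reals $a_Vb_{V'}$ and $a_{V'}b_V$ have disjoint supports. So for every point $z$,
$$V\sim V'\iff(\theta_{V'}\theta_V)^2z\ne z.\tag{6}$$

### Step 3. Recovering the graph

Regard $G$ as a point of $2^\omega\times2^\omega$. The point $\theta_WG$ is generic over $C$, so there is a $C$-functional $u$ with $u(\theta_WG)\in\rho[\theta_WG\oplus A]$.

Put $E=X^*\oplus h(H)$. Each of $G$ and $\theta_WG$ is computable from the other together with $W\oplus X\oplus H$. Applying $\rho$, we obtain a-functionals $\Phi,\Phi'$ with
$$u(\theta_{g(Y)}G)=\Phi\big(f(G),Y,E\big),\qquad f(G)=\Phi'\big(u(\theta_{g(Y)}G),Y,E\big).\tag{7}$$
Since $S$ bounds $\rho$, there is also a Turing functional $\Lambda$ with
$$G=\Lambda\big((f(G)\oplus S)^\sharp\big).\tag{8}$$

These statements are $\Pi^0_2$ in $(G\oplus Y\oplus H\oplus C)^\sharp$. Keep $H$ fixed. By (G3), there is $k$ such that (7) and (8) hold at every pair generic over $C\oplus H$ that agrees with $(G,Y)$ on the first $k$ bits of $Y$ and of both coordinates of $G$.

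Let $\mathcal O$ be the set of points generic over $C\oplus H\oplus Y$ that agree with $G$ on those bits. By (8), $f$ is injective on $\mathcal O$.

Take a large $k'\ge k$. Let $(Y_p)_{p\in\omega}$ list, computably in $Y$, the finite modifications of $Y$ extending $Y\upharpoonright k'$. Put $W_p=g(Y_p)$. By continuity of $g$, we may choose $k'$ so that the first $k$ bits of $a_{W_p}$ and of $b_{W_p}$ do not depend on $p$.

Then $\theta_{W_q}\theta_{W_p}$ fixes the first $k$ bits of both coordinates. It is a homeomorphism computable in $C\oplus H\oplus Y$, so it maps $\mathcal O$ into $\mathcal O$. Define
$$\Theta_{pq}(Z)=\Phi'\big(\Phi(Z,Y_p,E),Y_q,E\big).$$

Let $z\in\mathcal O$. Apply the first identity of (7) at $(z,Y_p)$ and the second at $(\theta_{W_q}\theta_{W_p}z,Y_q)$. In both, the argument of $u$ is $\theta_{W_p}z$. Therefore
$$\Theta_{pq}(f(z))=f(\theta_{W_q}\theta_{W_p}z).$$
By (6) and injectivity of $f$ on $\mathcal O$,
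$$W_p\sim W_q\iff\Theta_{pq}\big(\Theta_{pq}(f(G))\big)\ne f(G).$$

The right side uses a fixed finite number of jumps, uniformly in $p$ and $q$. So the graph is arithmetic in $f(G)\oplus E\oplus Y$, and so is the set of lengths $\ge5$ of its induced cycles. By (N) and Lemma 6.1, that set computes $X$. ∎

This completes the proofs of Theorem 4.1 and Theorem A.

## 7. Coding countable relations

Fix a real $L=\bigoplus_nL_n$, belonging to every closed class, with two properties.

- **(L1)** The degrees $\ell_n=[L_n]$ are pairwise incomparable.
- **(L2)** If $Y\le_rL$ and $L_n\le_{\rm T}Y$, then $L_n\le_rY$.

For $r={\rm a}$, take $L\le_{\rm T}\emptyset^{\sharp\sharp\sharp}$ generic over $\emptyset$.

For the other reducibilities, take a Martin-Löf random $L\le_{\rm T}\emptyset''$ of hyperimmune-free degree, using the hyperimmune-free basis theorem. Its columns are Turing incomparable by van Lambalgen's theorem. Every $Y\le_{\rm T}L$ has hyperimmune-free degree, so every real computable from $Y$ is tt-reducible to $Y$. See [DH] for these facts.

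Fix $R\le_{\rm T}L^{\sharp\sharp\sharp}$ generic over $L$. Let $\kappa_n$ be the bit $R(n)$ followed by $L_n$.

Let $U$ be an array of bits indexed by pairs $(n,\sigma)$, where $\sigma$ is a nonempty binary string. Let $K=\bigoplus_nK_n$. Define
$$V(n,m)=K_n(m)+U\big(n,\kappa_n\upharpoonright(m+1)\big)\pmod2.\tag{9}$$
Clearly $K_n\le_{\rm tt}L_n\oplus U\oplus V$. The next lemma is a converse.

**Lemma 7.1.** *Let $(U,K)$ be generic over $L\oplus R$, and let $Y\le_rL$. If $Z\le_rY\oplus U\oplus V$ and $Z\le_rK$, then $Z\le_r\bigoplus_{n\in F}K_n$ for some finite $F\subseteq\{n:L_n\le_rY\}$.*

*Proof.* By (G1), $(U,V)$ is also generic over $L\oplus R$. Write
$$Z=\Phi(\hat Y,U,V)=\Phi'(O,K).\tag{10}$$
For $r\ne{\rm a}$, we take $\hat Y=Y$, $O=\emptyset$, and $r$-functionals $\Phi,\Phi'$. For $r={\rm a}$, (G2) lets us take $\hat Y=Y^{(N)}$ and $O=\emptyset^{(N)}$ for some $N$, with Turing functionals $\Phi,\Phi'$.

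Regard $K$ as a function of $(U,V)$ through (9). By (G3), there is a finite set $\Delta$ of coordinates such that the second equality in (10) holds at every finite modification of $(U,V)$ that is unchanged on $\Delta$.

Call a coordinate outside $\Delta$ *essential* if two such modifications, differing only at that coordinate, give different values. The set of essential coordinates is c.e. in $\hat Y$. To enumerate it, search for conflicting computations of $\Phi$ on two finite assignments that are correct on $\Delta$, have the same domain, and differ at just one coordinate. Any such assignments can be completed using $(U,V)$.

If the $U$-coordinate $(n,\sigma)$ is essential, then $\sigma\subset\kappa_n$. Otherwise changing it would not change $K$. In particular, $\sigma(0)=R(n)$.

Since $R$ is 1-generic relative to $\hat Y$, no infinite subset of its graph is c.e. in $\hat Y$. Hence only finitely many columns $n$ contain essential $U$-coordinates.

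Let $F$ be the set of columns containing infinitely many. If $n\in F$, then $\hat Y$ enumerates arbitrarily long initial segments of $\kappa_n$. So $L_n\le_{\rm T}\hat Y$, and therefore $L_n\le_rY$, using (L2) when $r\ne{\rm a}$.

Changing the $V$-coordinate $(n,m)$ has the same effect on $K$ as changing the $U$-coordinate $(n,\kappa_n\upharpoonright(m+1))$. If the former is essential, the latter is therefore essential or in $\Delta$. So only finitely many essential $V$-coordinates lie outside the columns in $F$.

Now keep $U$ fixed and change inessential $V$-coordinates outside $\Delta$ one at a time. We find that $\Phi'(O,K')=Z$ for every finite modification $K'$ of $K$ that agrees with $K$ on the columns in $F$ and on a fixed finite set. Apply Lemma 2.1(a) with $E=O\oplus\bigoplus_{n\in F}K_n$. ∎

Let $N(\mathbf l,\mathbf w,\mathbf k)$ be the set of minimal degrees $\mathbf y\le\mathbf l$ such that $\mathbf y\vee\mathbf w$ and $\mathbf k$ have a nonzero common lower bound. For generic $(U,K)$ as above, Lemma 7.1 and (L1) give
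$$N([L],[U\oplus V],[K])=\{\ell_n:n\in\omega\},\qquad(\ell_n\vee[U\oplus V])\wedge[K]=[K_n].\tag{11}$$

Define the partial lattice term
$$t(\mathbf y,\bar{\mathbf p})=\Big(\big((\mathbf y\vee\mathbf p_1)\wedge\mathbf p_2\big)\vee\big((\mathbf y\vee\mathbf p_3)\wedge\mathbf p_4\big)\Big)\wedge\mathbf p_5 .$$
Let $M$ be a closed class and $Z=\bigoplus_nZ_n\in M$. We claim that there are parameters $\bar{\mathbf p}$ in $\mathcal D_r(M)$ with
$$t(\ell_n,\bar{\mathbf p})=[Z_n]\quad\text{for all }n.\tag{12}$$

Take $(U,K)\in M$ generic over $L\oplus R\oplus Z$. Let $\tilde K$ be the bitwise sum of $K$ and $Z$. Then $(U,\tilde K)$ is also generic. Define $V$ and $\tilde V$ from these two pairs by (9), and put
$$\bar{\mathbf p}=\big([U\oplus V],[K],[U\oplus\tilde V],[\tilde K],[Z]\big).$$
By (11), $t(\ell_n,\bar{\mathbf p})$ is the meet of $[K_n\oplus\tilde K_n]=[K_n\oplus Z_n]$ with $[Z]$. By Lemma 2.1(b), this meet exists and equals $[Z_n]$. This proves (12).

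Call a $j$-ary relation on $\mathcal D_r(M)$ *small* if it is empty or has the form $\{([Z^1_n],\dots,[Z^j_n]):n\in\omega\}$ with $Z^1,\dots,Z^j\in M$. For $M=2^\omega$, small means countable.

**Theorem 7.2.** *For each $j$ there is a formula, independent of $M$, whose instances with parameters in $\mathcal D_r(M)$ define exactly the small $j$-ary relations.*

*Proof.* Use the formula defining
$$\big\{\big(t(\mathbf y,\bar{\mathbf p}^1),\dots,t(\mathbf y,\bar{\mathbf p}^j)\big):\mathbf y\in N(\mathbf l,\mathbf w,\mathbf k)\text{ and all these terms are defined}\big\}.$$
By (11) and (12), every small nonempty relation has this form. Taking $\mathbf k=\mathbf 0$ gives the empty relation.

Conversely, given parameters, choose $S\in M$ whose degree bounds them. The definition involves only degrees below $[S]$. By (I), the set of tuples of $S$-indices representing members of the relation is arithmetic in $S^\sharp$. So the relation is small. ∎

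## 8. Proof of Theorem B

Fix a closed class $M$.

**Lemma 8.1.** *For every $Z=\bigoplus_nZ_n\in M$ there is a degree $\mathbf p_Z\ge[Z]$ in $\mathcal D_r(M)$ with the following property. If $\rho$ is an isomorphism between ideals, $\mathbf p_Z\in\operatorname{dom}\rho$, and $\rho(\mathbf p_Z)\le[S]$, then $S^\sharp$ computes a sequence of representatives of the degrees $\rho[Z_n]$.*

*Proof.* By (12), choose $\bar{\mathbf p}$ and $\bar{\mathbf q}$ with $t(\ell_n,\bar{\mathbf p})=[Z_n]$ and $t(\ell_n,\bar{\mathbf q})=\ell_{n+1}$. Let $\mathbf p_Z$ be the join of $[L]$, $[Z]$ and these parameters. Then
$$\rho(\ell_{n+1})=t(\rho(\ell_n),\rho(\bar{\mathbf q})),\qquad\rho[Z_n]=t(\rho(\ell_n),\rho(\bar{\mathbf p})).$$
Fix $S$-indices for $\rho(\ell_0)$ and for the images of the parameters. By (I), $S^\sharp$ finds $S$-indices for all the displayed degrees by recursion on $n$. ∎

Fix an array $D=(D_\tau)\in M$ generic over $\emptyset$, and let $\mathbf p=\mathbf p_D$.

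**Lemma 8.2.** *Let $\rho:I\to J$ be an isomorphism between ideals, with $\mathbf p\in I\cap J$ and $\mathbf x\in I$. Suppose that $\rho(\mathbf p)$, $\rho^{-1}(\mathbf p)$, $\mathbf x$ and $\rho(\mathbf x)$ are all $\le[S_0]$. If $I\cap J$ contains the degree of a real generic over $S_0^{\sharp\sharp}$, then $\rho(\mathbf x)=\mathbf x$.*

*Proof.* By Lemmas 8.1 and 3.2, $S=S_0^\sharp$ bounds $\rho$. It also computes representatives of $\mathbf x$ and $\rho(\mathbf x)$. Split the generic real into a triple, and apply Theorem 4.1 to $\rho$ and to $\rho^{-1}$. ∎

### Part (1)

Let $X\in M$, and apply Lemma 8.1 to $Z_n=L_{X(n)}$. It gives a sequence in $M'$ whose $n$th term has degree $\rho(\ell_0)$ exactly when $X(n)=0$. By (I), $X\in M'$. By symmetry, $M=M'$.

For any $\mathbf x\in\mathcal D_r(M)$, the real $S_0$ and the generic required in Lemma 8.2 can now be found in $M$. So $\rho(\mathbf x)=\mathbf x$. ∎

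### Part (2)

By Theorem 7.2, first-order formulas in $\mathcal D_r(M)$ can quantify over small relations.

*The interpretation.* A *frame* is a model of Robinson arithmetic whose domain and operations are small, and in which every small subset containing zero and closed under successor is the whole domain. This is a first-order condition on the coding parameters. Frames exist: transfer ordinary arithmetic to $\{\ell_n:n\in\omega\}$.

In any small model of Robinson arithmetic, (I) lets us find by recursion a sequence in $M$ of representatives of the numerals. So the standard part is small, and every frame is isomorphic to $(\omega,+,\times)$.

The same sequences, with (I), show that the small subsets of a frame correspond exactly to the members of $M$. They also show that the unique isomorphism between any two frames is small. Identifying all frames along these isomorphisms gives a parameter-free interpretation of $(\omega,M,+,\times,\in)$.

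*Defining the degree of a coded real.* A *chart* consists of a coded real $A\in M$ and a small function $c$ from the $A$-indices in a frame to degrees, such that
$$[\Psi_i(A)]\longmapsto c(i)$$
is a well-defined order isomorphism from the degrees below $[A]$ onto a principal ideal. We identify the chart with this isomorphism.

Being a chart is first-order, because statements about the reals $\Psi_i(A)$ can be made in the interpreted arithmetic. Likewise, for a chart $\rho$ and a coded real $E$, the statement $\rho[E]=\mathbf e$ is first-order. It says that $E=\Psi_i(A)$ and $c(i)=\mathbf e$ for some $i$. By (I), the identity on any principal ideal of $\mathcal D_r(M)$ is a chart.

In the following formula, capital letters range over coded reals and bold letters over degrees. Let $\operatorname{Rep}(X,\mathbf x)$ be
$$\forall E_0,\mathbf e_0\ \ \exists E_1,\mathbf e_1\ \ \forall E_2,\mathbf e_2\ \ \exists\text{ a chart }\rho\text{ such that}$$
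$$\rho[X]=\mathbf x,\quad\rho[E_0]=\mathbf e_1,\quad\rho[E_1]=\mathbf e_0,\quad[E_2]\in\operatorname{dom}\rho,\quad\mathbf e_2\in\operatorname{ran}\rho .$$
We show that $\operatorname{Rep}(X,\mathbf x)$ holds if and only if $\mathbf x=[X]$.

Suppose $\mathbf x=[X]$. Choose $\mathbf e_1=[E_0]$ and $E_1\in\mathbf e_0$. Given $E_2$ and $\mathbf e_2$, take the identity on a sufficiently large principal ideal.

Conversely, suppose $\operatorname{Rep}(X,\mathbf x)$. Take $E_0\in\mathbf p$ and $\mathbf e_0=\mathbf p$, and obtain $E_1$ and $\mathbf e_1$. Choose $S_0\in M$ whose degree bounds $[X]$, $\mathbf x$, $[E_1]$ and $\mathbf e_1$. Take $E_2\in M$ generic over $S_0^{\sharp\sharp}$, and put $\mathbf e_2=[E_2]$.

The resulting chart has $\rho(\mathbf p)=\mathbf e_1$ and $\rho^{-1}(\mathbf p)=[E_1]$, and both its domain and its range contain $[E_2]$. By Lemma 8.2, $\mathbf x=\rho[X]=[X]$.

None of the formulas mentions $M$ or $\mathbf p$. ∎
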